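\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title[On the local minimality of regular polygons]
{On the local minimality of regular polygons in the P\'olya--Szeg\H o problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Polygonal Faber--Krahn inequality, torsional rigidity,
reflection symmetry, linear operator pencil}
\subjclass[2020]{Primary 35P15; Secondary 49Q10}

\begin{document}

\begin{abstract}
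P\'olya and Szeg\H o conjectured that among all $n$-gons of a given area the
regular one has the smallest first Dirichlet eigenvalue and the largest
torsional rigidity. We prove the local form of both conjectures for every
$n\ge 5$: modulo similarities, the regular polygon is a strict, non-degenerate
local extremum. The same holds for the sharp constant of every embedding
$H^1_0\subset L_q$, $1\le q<\infty$. The proof uses the reflection symmetry to
reduce the second variation to a linear pencil. Earlier proofs of local
minimality of the eigenvalue were computer-assisted and covered $n=5,6$.
\end{abstract}

\maketitle

\section{Introduction and results}

Two classical isoperimetric problems of mathematical physics concern the quantity
\begin{equation}\label{lambda:eq}
\lambda(\Omega;q)=\min\Bigl\{\int_\Omega|\n v|^2dx:\
v\in H^1_0(\Omega),\ \int_\Omega |v|^q dx=1\Bigr\},\qquad 1\le q<\infty,
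\end{equation}
where $\Omega\subset\R^2$ is a bounded domain. For $q=2$ this is the first
eigenvalue of the Dirichlet Laplacian, and for $q=1$ it is the reciprocal of the
torsional rigidity. The product
\[
\cJ_q(\Omega)=|\Omega|^{2/q}\lambda(\Omega;q)
\]
is invariant under similarities, and it is smallest for the disc. G.~P\'olya and
G.~Szeg\H o \cite{PS} showed by Steiner symmetrization that among triangles and
quadrilaterals $\cJ_1$ and $\cJ_2$ are smallest for the equilateral triangle and
the square. The corresponding statement for $n$-gons with $n\ge5$ is known as
the P\'olya--Szeg\H o conjecture. Symmetrization is of no help here, since it
increases the number of sides. The history of the question can be found in
\cite[\S 3.3]{He} and \cite{BB1}.

The analogues of the conjecture for the logarithmic capacity and for the Cheeger
constant were proved in \cite{SZ} and \cite{BF}. For the functionals $\cJ_q$ even
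the local problem has been difficult. Second shape derivatives on polygons were
found by A.~Laurain \cite{La} for the torsion problem and by B.~Bogosel,
D.~Bucur \cite{BB1} for the eigenvalue. In \cite{BB1} the Hessian of $\cJ_2$ at
the regular $n$-gon was split into $2\times2$ blocks by the discrete Fourier
transform. Their entries involve solutions of boundary-value problems which are
not known explicitly, and their signs were studied numerically for small $n$.
In \cite{BB2} this was turned into a proof of local minimality for $n=5,6$ by
means of interval arithmetic. For large $n$, minimality within a special class
of polygons was obtained by E.~Indrei \cite{In}.

The present paper answers the question left open in \cite{BB1}, \cite{BB2}: is
the regular $n$-gon a local minimizer for every $n$? We show that it is, for all
$q$ at once, and without numerical computation.

We identify $\R^2$ with $\C$ and put $\beta=\pi/n$. Let $P$ be the open regular
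polygon with the vertices
\[
a_j=e^{i(2j+1)\beta},\qquad j\in\mathbb Z/n\mathbb Z .
\]
For a polygon $P'$ with vertices $a_j'$ close to $a_j$ we measure the deviation
from regularity by
\begin{equation}\label{dist:eq}
d(P')^2=\min_{\alpha,\omega\in\C}\sum_j|a_j'-\alpha a_j-\omega|^2 .
\end{equation}
Thus $d(P')=0$ if and only if $P'$ is regular.

\begin{theorem}\label{t1}
Let $n\ge4$ and $1\le q<\infty$. There exist $\varepsilon>0$ and $\gamma>0$,
depending on $n$ and $q$, such that
\[
\cJ_q(P')\ge \cJ_q(P)+\gamma\, d(P')^2
\]
for every $n$-gon $P'$ whose vertices satisfy $|a_j'-a_j|<\varepsilon$ for all $j$.
\end{theorem}

For $q=1,2$ the functional $\cJ_q$ is a smooth function of the $2n$ coordinates
of the vertices. Theorem \ref{t1} then says that its Hessian at $P$ has $2n-4$
positive eigenvalues, besides the four zero eigenvalues due to similarities.
This is the property tested in \cite{BB1}, \cite{BB2}.

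The result is local. We do not prove the global conjecture, and our constants
$\varepsilon$, $\gamma$ are not explicit. The restriction $n\ge 4$ serves only to
ensure that $P$ has no acute angles, see Lemma \ref{u:lem}(2).

The method comes from the spectral theory of periodic operators.
L.~Friedlander \cite{Fr} found that for an operator with a reflection symmetry
the Floquet problem is governed by a \emph{linear} Hermitian pencil in the
cosine of the quasi-momentum. N.~Filonov and A.~Sobolev \cite{FS} gave a version
of this reduction in terms of quadratic forms, in which the Dirichlet problem on
the cell is allowed to have a kernel. We apply their scheme to the second
variation of $\cJ_q$, which is periodic in the angular direction. The cell problem
does have a kernel here, generated by the rotation of $P$, and it lets us
eliminate the tilts of the sides. The new observation is that the remaining
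pencil is monotone and has the Perron--Frobenius property. The translations of
$P$ give it a positive null vector at the first non-zero quasi-momentum, and
this fixes its sign at all the higher ones. The use of rigid motions as explicit
solutions on a fundamental domain is familiar from index computations for
minimal surfaces, see e.g.\ \cite{KW}.

\section{The second variation}

\subsection{The extremal function}
Let $u\ge0$ be any minimizer in \eqref{lambda:eq} for $\Omega=P$, and let
$\lambda=\lambda(P;q)$. Then $u$ is smooth and positive in $P$, and
\[
-\Delta u=f,\qquad f:=\lambda u^{q-1}.
\]
On a convex polygon, for all $r>2$ close enough to $2$, solutions of the
Dirichlet problem with right-hand side in $L_r$ belong to $W^{2,r}$, see
\cite[\S 4.4]{Gr}. Hence $u\in H^2(P)$, and $\n u$ is H\"older continuous on
$\overline P$. Let $\nu$ be the outer unit normal, and $\tau=i\nu$ the unit
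tangent. On $\p P$ we have $\n u=-g\nu$, where $g=|\n u|$ vanishes at the
vertices and, by the Hopf lemma, is positive elsewhere. Put
\[
U=(q-1)\lambda u^{q-2},\qquad
Q_P[v]=\int_P\bigl(|\n v|^2-U|v|^2\bigr)dx .
\]
Note that $\n f=U\n u$. Sesquilinear forms are denoted by the same letters as
the corresponding quadratic forms.

\begin{lemma}\label{u:lem}
\begin{enumerate}
\item The function $u$ is invariant under all symmetries of $P$.
\item $U\in L_r(P)$ for some $r>1$. Consequently the form $\int U|v|^2dx$ is
compact in $H^1(P)$.
\item If $v\in H_0^1(P)$, $v\ne0$ and $\int_P fv\,dx=0$, then $Q_P[v]>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (2). Only the case $1<q<2$ needs attention. Since $P$ has no acute
angles, $\overline P$ is a finite union of closed rectangles. Let $\Pi$ be one of
them, $\Delta_\Pi$ its Dirichlet Laplacian, and $\varphi_\Pi>0$ the first
eigenfunction, which is a product of two sines. As $u$ is positive and
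superharmonic, $u\ge e^{t\Delta_\Pi}u$ in $\Pi$. The sine expansion and the bound
$|\sin jt|\le j|\sin t|$ show that for large $t$ the right-hand side exceeds a
positive multiple of $\varphi_\Pi$. So $u^{-\sigma}\in L_1(P)$ for all
$\sigma<1$, and (2) follows.

For $q=2$, claims (1) and (3) follow from the simplicity of the first eigenvalue.
Let $q<2$. The identity
$\int(|\n v|^2-\lambda u^{q-2}|v|^2)=\int u^2|\n(v/u)|^2$, $v\in C_0^\infty(P)$,
implies that
\[
\int_P|\n v|^2dx\ge\lambda\int_P|v/u|^2u^q\,dx,\qquad v\in H_0^1(P).
\]
Thus $Q_P[v]\ge(2-q)\|\n v\|^2$, which gives (3). If $v\ge0$ is another minimizer,
then $\int(v/u)^2u^q\le1=\int(v/u)^qu^q$, and the equality case of Jensen's
inequality gives $v=u$. This proves (1).

Let $q>2$. If a bounded domain is convex and symmetric about a line, then
positive solutions of $-\Delta u=\lambda u^{q-1}$ which are continuous up to the
boundary and vanish there are symmetric about that line, see
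\cite[Theorem 1.3]{BN}. This gives (1). For (3) we adapt an argument of
C.-S.~Lin \cite{Lin}. By minimality, $Q_P\ge0$ on the subspace $\int fv=0$.
Suppose that $Q_P[v]=0$ for a real $v\ne0$ in this subspace. Since
$Q_P[v,u]=(2-q)\int fv=0$ and $Q_P[u]<0$, the function $v$ is a second Dirichlet
eigenfunction of $-\Delta-U$, with eigenvalue $0$. So
$v\in H^2(P)\cap C^1(\overline P)$, and by Courant's theorem it has exactly two
nodal domains. We have $(-\Delta-U)\p_ju=0$ and $(-\Delta-U)(x\cdot\n u)=2f$,
while $x\cdot\nu=\cos\beta$ on $\p P$. Green's formula gives
\begin{equation}\label{lin:eq}
\int_{\p P}g\,(\p_\nu v)\,\nu\,ds=0,\qquad \int_{\p P}g\,\p_\nu v\,ds=0 .
\end{equation}
If $v$ fails to be even about some axis of $P$, we replace it by its odd part.
The latter has a fixed sign on each side of the axis, and by the Hopf lemma this
contradicts the first equality in \eqref{lin:eq}. Suppose that $v$ is even about
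all axes. By unique continuation $\p_\nu v\not\equiv0$, so by the second equality
$\p_\nu v$ takes both signs on every side. Then the connected sets $\{v>0\}$ and
$\{v<0\}$ contain disjoint arcs joining two interlaced pairs of boundary points,
which is impossible.
\end{proof}

\subsection{Deformations of the polygon}
Let $S_j=[a_{j-1},a_j]$, and let $T_j$ be the triangle with base $S_j$ and apex
$0$. Denote by $\Xi$ the finite-dimensional space of continuous vector fields on
$\overline P$ which are affine on each $T_j$, with some norm $\|\cdot\|$. For
small $\xi\in\Xi$ the map $x\mapsto x+\xi(x)$ takes $P$ onto the polygon $P_\xi$
with the vertices $a_j+\xi(a_j)$. Let $B$ be the Jacobi matrix of $\xi$, and put
$F(t)=2\lambda t^q/q$. For non-negative $\tilde u\in H_0^1(P)$ define
\[
\cL(\tilde u,\xi)=\int_P\bigl(|(I+B^T)^{-1}\n\tilde u|^2-F(\tilde u)\bigr)
\det(I+B)\,dx .
\]
If $\tilde u$ is the pull-back of a non-negative minimizer for $P_\xi$, then
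\begin{equation}\label{pull:eq}
\cL(\tilde u,\xi)-\cL(u,0)=\lambda(P_\xi;q)-\lambda .
\end{equation}

The second variation is defined on the space
\[
W=\{w\in H^1(P):\ w=gV \text{ on }\p P,\ \text{where $V$ is affine on each }S_j\}.
\]
The function $V$ is determined by $w$, and it may jump at the vertices. Let
$V_j^-$ and $V_j^+$ be its values at $a_j$ taken from $S_j$ and from $S_{j+1}$.
A vector at $a_j$ is determined by its two normal components, and these can be
prescribed freely. Therefore the real elements of $W$ are exactly the functions
\[
w=v-\xi\cdot\n u,\qquad v\in H_0^1(P) \text{ real},\quad \xi\in\Xi,
\]
and then $V=\xi\cdot\nu$. Let $f_0$ be the boundary value of $f$, that is,
$f_0=\lambda$ for $q=1$ and $f_0=0$ for $q>1$. Put
\[
\Lambda=\frac{2\lambda}{q|P|},\qquad \kappa=\frac{\Lambda}{\sin2\beta}>0,
\]
and for $w\in W$ set
\begin{equation}\label{H:eq}
\begin{split}
\cH[w]=Q_P[w]&-f_0\int_{\p P}g|V|^2ds
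-\frac{\Lambda\cot\beta}{2}\sum_j\bigl(|V_j^-|^2+|V_j^+|^2\bigr)\\
&+\frac\kappa2\sum_j|V_j^-+V_j^+|^2 .
\end{split}
\end{equation}
For $q=1,2$ other expressions for the second variation are given in \cite{La},
\cite{BB1}.

\begin{lemma}\label{exp:lem}
Let $v\in H_0^1(P)$, $u+v\ge0$, and $\xi\in\Xi$. As
$\delta^2:=\|v\|_{H^1}^2+\|\xi\|^2\to0$,
\begin{equation}\label{exp:eq}
\cL(u+v,\xi)-\cL(u,0)+\Lambda\bigl(|P_\xi|-|P|\bigr)
=\cH[v-\xi\cdot\n u]+o(\delta^2).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Taylor expansion.} First we note that
\begin{equation}\label{taylor:eq}
\int_P\bigl|F(u+v)-F(u)-2fv-Uv^2\bigr|\,dx=o(\|v\|_{H^1}^2).
\end{equation}
For $q=1$ the integrand is zero, and for $q\ge2$ this follows from the Sobolev
embedding. For $1<q<2$ the integrand does not exceed $CUv^2\min(1,|v|/u)$. By
Lemma \ref{u:lem}(2) and dominated convergence, $U\min(1,|v|/u)\to0$ in $L_r$,
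and H\"older's inequality gives \eqref{taylor:eq}.

Write $p=\n u$, $\eta=\xi\cdot p$, $w=v-\eta$ and $b=\n v-B^Tp$. We have
\[
(I+B^T)^{-1}\n(u+v)=p+(I+B^T)^{-1}b,\qquad \det(I+B)=1+\tr B+\det B .
\]
Using \eqref{taylor:eq} and the equation for $u$ we obtain
$\cL(u+v,\xi)-\cL(u,0)=\cL_1+\cL_2+o(\delta^2)$, where
\begin{align*}
\cL_1&=\int_P\Bigl((|p|^2-F(u))\tr B-2p\cdot Bp\Bigr)dx,\\
\cL_2&=\int_P\Bigl(|b|^2-2Bp\cdot b+2(p\cdot b-fv)\tr B-Uv^2
+(|p|^2-F(u))\det B\Bigr)dx .
\end{align*}

\emph{Step 2: the linear term.} The integrand of $\cL_1$ equals
$\dv\bigl((|p|^2-F(u))\xi-2\eta p\bigr)$, so $\cL_1=-\int_{\p P}g^2V\,ds$.
For $\xi=x$ this reads $4\lambda/q=\int_{\p P}g^2\,x\cdot\nu\,ds$, so that the
mean value of $g^2$ on each side is $\Lambda$. Since $g$ is even about the
midpoints of the sides,
\begin{equation}\label{mean:eq}
\int_{S_j}g^2\varphi\,ds=\Lambda\int_{S_j}\varphi\,ds
\quad\text{for every affine function }\varphi .
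\end{equation}
In particular, $\cL_1=-\Lambda\int_{\p P}V ds$.

\emph{Step 3: the quadratic term.} Let $\xi_\tau=\xi\cdot\tau$. We claim that
\begin{equation}\label{L2:eq}
\cL_2=Q_P[w]-f_0\int_{\p P}gV^2ds+\sum_j\int_{S_j}g^2\xi_\tau\,\p_\tau V\,ds .
\end{equation}
Let $M$ be the Hessian matrix of $u$, so that $\n w=b-M\xi$ and $\tr M=-f$. Put
$\psi=p_1\xi_2-p_2\xi_1$ and $\n^\perp\psi=(\p_2\psi,-\p_1\psi)$. Then
$M\xi-Bp+(\tr B)p=\n^\perp\psi-f\xi$, whence
\begin{align*}
\cL_2-Q_P[w]=\int_P\Bigl(&2b\cdot(\n^\perp\psi-f\xi)-|M\xi|^2-2fv\tr B\\
&-2Uv\eta+U\eta^2+(|p|^2-F(u))\det B\Bigr)dx .
\end{align*}
The terms containing $v$ add up to $2\n v\cdot\n^\perp\psi-2\dv(fv\xi)$, and
their integral vanishes because $v\in H_0^1(P)$. Next we integrate by parts, using
the identities $U\eta=\xi\cdot\n f$ and $2\det B=\dv(\xi\tr B-B\xi)$ (the latter
in the sense of distributions):
\begin{align*}
\int_PU\eta^2dx&=-f_0\int_{\p P}gV^2ds
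-\int_Pf\bigl(\eta\tr B+p\cdot B\xi+\xi\cdot M\xi\bigr)dx,\\
-\int_PF(u)\det B\,dx&=\int_Pf\bigl(\eta\tr B-p\cdot B\xi\bigr)dx .
\end{align*}
By the Cayley--Hamilton theorem, $-|M\xi|^2-f\,\xi\cdot M\xi=|\xi|^2\det M$.
Collecting the terms, we get
\[
\cL_2-Q_P[w]+f_0\int_{\p P}gV^2ds
=\int_P\bigl(|\xi|^2\det M+|p|^2\det B-2B^Tp\cdot\n^\perp\psi\bigr)dx .
\]
The right-hand side is the integral of the $2$-form
\begin{multline*}
|\xi|^2dp_1\wedge dp_2+|p|^2d\xi_1\wedge d\xi_2-2(p\cdot d\xi)\wedge d\psi\\
=d\bigl(\psi\;p\cdot d\xi\bigr)+\tfrac12\,d\bigl(|\xi|^2(p_1dp_2-p_2dp_1)\bigr).
\end{multline*}
This is an algebraic identity in the four variables $p_1,p_2,\xi_1,\xi_2$. We apply
Stokes' formula on each $T_j$; the contributions of the interior edges cancel.
On $S_j$ we have $\psi=-g\xi_\tau$ and $p\cdot d\xi=-g\,dV$, so the first term
produces the sum in \eqref{L2:eq}.

The integral of the second term is continuous in $p\in H^1(P)$. It vanishes for
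smooth fields $p$ normal to every side, since then $p_1dp_2-p_2dp_1=0$ along the
sides. The field $\n u$ is an $H^1$-limit of such fields. Indeed, it is H\"older
continuous and vanishes at the vertices, so it can be cut off near them; after
that one uses a partition of unity and approximates the normal and tangential
components separately. This proves \eqref{L2:eq}.

\emph{Step 4: the area.} Since
$\int_P\det B\,dx=\frac12\sum_j\int_{S_j}(V\p_\tau\xi_\tau-\xi_\tau\p_\tau V)ds$,
\begin{equation}\label{area:eq}
|P_\xi|-|P|=\int_{\p P}V ds-\sum_j\int_{S_j}\xi_\tau\,\p_\tau V\,ds
+\frac12\sum_j\bigl[V\xi_\tau\bigr]_{S_j},
\end{equation}
where the brackets denote the increment from $a_{j-1}$ to $a_j$ along $S_j$.
The function $\xi_\tau\p_\tau V$ is affine on $S_j$. Thus \eqref{mean:eq},
\eqref{L2:eq} and \eqref{area:eq} give
\[
\cL_1+\cL_2+\Lambda(|P_\xi|-|P|)
=Q_P[w]-f_0\int_{\p P}gV^2ds+\frac\Lambda2\sum_j[V\xi_\tau]_{S_j}.
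\]
Write $\xi(a_j)=(\xi'+i\xi'')a_j$ with real $\xi',\xi''$. Then
$V_j^\pm=\xi'\cos\beta\pm\xi''\sin\beta$, and the corresponding values of
$\xi_\tau$ are $\xi''\cos\beta\mp\xi'\sin\beta$. So the vertex $a_j$ contributes
to the last term the amount
\[
\Lambda\sin\beta\cos\beta\,(\xi'^2-\xi''^2)
=\frac\kappa2(V_j^-+V_j^+)^2
-\frac{\Lambda\cot\beta}2\bigl((V_j^-)^2+(V_j^+)^2\bigr),
\]
in agreement with \eqref{H:eq}.
\end{proof}

Introduce the function
\[
\rho=(x_1\p_2u-x_2\p_1u)/\sin\beta
\]
and the space $K=\operatorname{span}\{\p_1u,\p_2u,\rho\}\subset W$. Its real
elements are the functions $\zeta\cdot\n u$, where $\zeta\in\Xi$ is an
infinitesimal rigid motion.

\begin{lemma}\label{K:lem}
$\cH[w_0,w]=0$ for all $w_0\in K$ and $w\in W$.
\end{lemma}

\begin{proof}
By the previous proof, $\cH[v-\xi\cdot\n u]=\cL_2+\Lambda\int_P\det B\,dx$ for all
real $v\in H_0^1(P)$ and $\xi\in\Xi$. It suffices to check that this expression
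does not change when $\xi$ is replaced by $\xi+\zeta$. The terms containing $v$
depend on $\xi$ only through $B+B^T$, which does not change. The other terms
form the quadratic Taylor term at $\xi=0$ of the smooth function
$\Phi(\xi)=\cL(u,\xi)+\Lambda|P_\xi|$ on $\Xi$. Composing the map $x+\xi(x)$ with a
rigid motion does not affect $\Phi$, so
$\Phi(t\xi)=\Phi(t(\xi+\zeta)+O(t^2))$. As $d\Phi(0)=0$, the claim follows by
comparing the coefficients of $t^2$.
\end{proof}

The core of the paper is the following statement about the form $\cH$.

\begin{theorem}\label{t2}
Let $w\in W$ satisfy
\begin{equation}\label{constr:eq}
\int_{\p P}V ds=0,\qquad \int_Pfw\,dx=0 .
\end{equation}
Then $\cH[w]\ge0$, with equality only for $w\in K$.
\end{theorem}

\begin{proof}[Derivation of Theorem \ref{t1} from Theorem \ref{t2}]
If Theorem \ref{t1} is false, there are non-regular polygons $P_m\to P$ with
$\cJ_q(P_m)\le\cJ_q(P)+o(d(P_m)^2)$. The optimal pairs $(\alpha,\omega)$ in
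\eqref{dist:eq} tend to $(1,0)$. After applying the similarities
$x\mapsto(x-\omega)/\alpha$ we may assume that $P_m=P_{\xi_m}$, where the fields
$\xi_m\ne0$ tend to zero and satisfy
\begin{equation}\label{gauge:eq}
\xi(0)=0,\qquad \sum_j\xi(a_j)=0,\qquad \sum_j\xi(a_j)\overline{a_j}=0 .
\end{equation}
Then $d(P_m)\asymp\|\xi_m\|$. The real part of the last condition means that
$\int_{\p P}\xi\cdot\nu\,ds=0$, so $|P_m|-|P|=O(\|\xi_m\|^2)$ by \eqref{area:eq}.
By the definition of $\Lambda$, our assumption now takes the form
\begin{equation}\label{contra:eq}
\lambda(P_m;q)-\lambda+\Lambda(|P_m|-|P|)\le o(\|\xi_m\|^2).
\end{equation}

Let $u_m$ be the pull-back of a non-negative minimizer for $P_m$. Then
$\|u_m\|_{L_q}\to1$ and $\|\n u_m\|^2\to\lambda$. By the compactness of the
Sobolev embedding, a subsequence converges in $H_0^1(P)$ to a minimizer $u$ for
$P$. We use this $u$ in the constructions above. Put
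\[
v_m=u_m-u,\qquad w_m=v_m-\xi_m\cdot\n u,\qquad
\delta_m^2=\|v_m\|_{H^1}^2+\|\xi_m\|^2 .
\]
By \eqref{pull:eq}, \eqref{exp:eq} and \eqref{contra:eq},
\begin{equation}\label{limsup:eq}
\limsup\cH[w_m/\delta_m]\le0 .
\end{equation}
We may assume that $\xi_m/\delta_m\to\xi$, and that $v_m/\delta_m\to v$ weakly in
$H_0^1(P)$. The function $w=v-\xi\cdot\n u$ satisfies the first condition in
\eqref{constr:eq}. The normalization $\int_Pu_m^q\det(I+B_m)\,dx=1$ and
\eqref{taylor:eq} give
\[
0=\int_P(qu^{q-1}v+u^q\dv\xi)\,dx=q\int_Pu^{q-1}w\,dx,
\]
which is the second condition. The form $\cH$ is the sum of the Dirichlet
integral and a compact form, so $\cH[w]\le0$ by \eqref{limsup:eq}. By Theorem
\ref{t2}, $w=-\zeta\cdot\n u$ for an infinitesimal rigid motion $\zeta$.
Comparing the boundary values we see that $\xi(a_j)=\zeta(a_j)$ for all $j$, and
then \eqref{gauge:eq} forces $\zeta=0$ and $\xi=0$. Thus $w=0$. Now
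\eqref{limsup:eq} implies that $\|\n w_m\|=o(\delta_m)$. Together with
$\|\xi_m\|=o(\delta_m)$ this gives $\|v_m\|_{H^1}=o(\delta_m)$, contrary to the
definition of $\delta_m$.
\end{proof}

\section{Boundary-value problems on the half-cell}

Let $G$ be the open upper half of the triangle $T_0$. Its sides are the apothem,
a radius and half of a side of $P$:
\[
A=[0,\cos\beta],\qquad R=[0,a_0],\qquad S=[\cos\beta,a_0].
\]
In this section all functions are real. We write
\[
Q[\psi]=\int_G\bigl(|\n\psi|^2-U|\psi|^2\bigr)dx
\]
and introduce the spaces
\[
Y=\{y\in H^1(G):\ y|_{R\cup S}=0\},\qquad
Z=\{z\in H^1(G):\ z|_{A\cup S}=0\}.
\]
Let also $P^+=P\cap\{x_2>0\}$. By a \emph{solution} in a subdomain of $P$ we mean
an $H^1$-function satisfying $-\Delta\psi=U\psi$ there. The elements of $K$ are
solutions in $P$.

\begin{lemma}\label{max:lem}
The form $Q$ is coercive on $Y$. If $\psi$ is a solution in $G$ or in $P^+$ with
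non-negative trace, then either $\psi\equiv0$ or $\psi>0$ in that domain.
\end{lemma}

\begin{proof}
An axis of symmetry cuts $P$ into two halves. Odd extension and Lemma
\ref{u:lem}(3) show that $Q_P[v]>0$ for every non-zero $v\in H_0^1(P)$ supported in
such a half. The even extension of $y\in Y$ across $A$ belongs to $H_0^1(T_0)$,
and $T_0$ lies in a half of $P$. So $Q[y]>0$ for $y\ne0$, and coercivity follows
from Lemma \ref{u:lem}(2).

The negative part $\psi_-$ of $\psi$ has zero trace. Testing the equation with it
we get $Q_P[\psi_-]=0$, so $\psi_-=0$. Since $U\ge0$, the function $\psi$ is
superharmonic, and the strong maximum principle applies.
\end{proof}

Two explicit solutions will be used. The function $\rho$ is odd about every axis
of $P$, so
\begin{equation}\label{rho:eq}
\rho|_{A\cup R}=0,\qquad \rho|_S=\frac{x_2}{\sin\beta}\,g,\qquad
\rho>0\ \text{ in }G .
\end{equation}
The function $-\p_2u$ vanishes on the line $x_2=0$ and equals $g\nu_2\ge0$ on the
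rest of $\p P^+$. Therefore
\begin{equation}\label{zstar:eq}
z_*:=-\p_2u/\sin\beta>0\ \text{ in }P^+,\qquad z_*|_G\in Z .
\end{equation}

Next we solve two problems with the Neumann condition on $A$.

\begin{lemma}\label{bvp:lem}
\begin{enumerate}
\item For each $z\in Z$ there is a unique $Nz\in z+Y$ such that $Q[Nz,y]=0$ for
all $y\in Y$. The operator $N:Z\to H^1(G)$ is linear and bounded, and $Nz$
minimizes $Q$ on $z+Y$.
\item There is a unique $\chi\in H^1(G)$ such that $\chi|_R=0$, $\chi|_S=g$ and
$Q[\chi,y]=0$ for all $y\in Y$. It satisfies $\chi>\rho$ in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $-\p_1u+\cot\beta\,\p_2u$ has the boundary values required of
$\chi$. So everything except the last inequality follows from the coercivity of
$Q$ on $Y$. The negative part of $\chi$ lies in $Y$, and testing with it gives
$\chi\ge0$. Since $x_2\le\sin\beta$ on $S$, we see from \eqref{rho:eq} that the
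solution $\chi-\rho$ has a non-negative trace, which is not identically zero.
It remains to use Lemma \ref{max:lem}.
\end{proof}

We also need a weak form of the Hopf lemma.

\begin{lemma}\label{hopf:lem}
Let $(\Gamma,X)$ be one of the pairs $(R,Z)$, $(A,Y)$. Let $\psi\ge0$ be a
non-zero solution in $G$ with $\psi|_\Gamma=0$. Then $Q[\psi,\varphi]\le0$ for all
non-negative $\varphi\in X$, and the functional $Q[\psi,\,\cdot\,]$ does not
vanish identically on $X$.
\end{lemma}

\begin{proof}
For $t>0$ the function $\min(\varphi,t\psi)$ belongs to $H_0^1(G)$. Testing the
equation with it and dropping a non-negative term, we get
\[
\int_{\{\varphi<t\psi\}}\n\psi\cdot\n\varphi\,dx\le\int_GU\psi\varphi\,dx .
\]
As $\psi>0$ in $G$, the limit $t\to\infty$ gives the first claim. Suppose that
$Q[\psi,\,\cdot\,]=0$ on $X$. Extend $\psi$ by zero to the mirror image of $G$ in
$\Gamma$. The extension is non-negative and superharmonic in the doubled domain,
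and it vanishes on an open set. Hence $\psi\equiv0$, a contradiction.
\end{proof}

\section{The Dirichlet--Neumann forms}

\subsection{Two positive functionals}
Define bounded linear functionals on $Z$ by
\[
\ell_0(z)=-Q[\rho,z],\qquad \ell_1(z)=-Q[\chi-\rho,z].
\]
They represent the inner normal derivatives of $\rho$ and $\chi-\rho$ on $R$, and
they vanish on $H_0^1(G)$.

\begin{lemma}\label{ell:lem}
We have $|\ell_j(z)|\le\ell_j(|z|)$ for $z\in Z$, $j=0,1$. Moreover,
$\ell_1(z_*)>0$.
\end{lemma}

\begin{proof}
By \eqref{rho:eq} and Lemmas \ref{bvp:lem}(2), \ref{hopf:lem}, both functionals
are non-zero and take non-negative values on non-negative functions. This gives
the first claim. Smooth functions vanishing near $A\cup S$ are dense in $Z$, so
$\ell_1(z)\ne0$ for one of them. Its support is a compact subset of $P^+$, so
$|z|\le Cz_*$ by \eqref{zstar:eq}. Thus $0<|\ell_1(z)|\le C\ell_1(z_*)$.
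\end{proof}

\subsection{Floquet decomposition}
The form $\cH$ is invariant under the rotation by $2\beta$. Therefore the complex
space $W$ is the $\cH$-orthogonal sum of the subspaces
\[
W_k=\{w\in W:\ w(e^{2i\beta}x)=e^{2ik\beta}w(x)\},\qquad
k\in\mathbb Z/n\mathbb Z .
\]
Complex conjugation preserves $\cH$ and maps $W_k$ onto $W_{-k}$, so we assume
that $0\le k\le n/2$. Put
\[
c=\cos k\beta,\qquad s=\sin k\beta .
\]
Given $w\in W_k$, write $w=w_{\rm e}+iw_{\rm o}$ on $T_0$, with $w_{\rm e}$ even
and $w_{\rm o}$ odd in $x_2$. On $S_0$ write $V=h+i\phi\,x_2/\sin\beta$; the
numbers $h$ and $\phi$ describe the shift and the tilt of the side. On $R$ the
Floquet condition reads
$w_{\rm e}+iw_{\rm o}=e^{2ik\beta}(w_{\rm e}-iw_{\rm o})$. Thus $W_k$ is
identified with the space of pairs $w_{\rm e},w_{\rm o}\in H^1(G)$ such that
\begin{equation}\label{pair:eq}
w_{\rm e}|_S=hg,\qquad w_{\rm o}|_S=\phi\rho|_S,\qquad w_{\rm o}|_A=0,\qquad
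s\,w_{\rm e}|_R=c\,w_{\rm o}|_R
\end{equation}
for some $h$, $\phi$. At the vertex $a_0$,
\[
V_0^-+V_0^+=h+i\phi+e^{2ik\beta}(h-i\phi)=2e^{ik\beta}(ch+s\phi).
\]
In all the other terms of \eqref{H:eq} the even and odd parts do not interact.
Hence
\begin{equation}\label{half:eq}
\frac{\cH[w]}{2n}=Q[w_{\rm e}]+Q[w_{\rm o}]-m_0|h|^2-m_1|\phi|^2
+\kappa|ch+s\phi|^2,
\end{equation}
with real constants $m_0$, $m_1$ independent of $k$. The function $i\rho\in W_0$
has $w_{\rm e}=0$, $w_{\rm o}=\rho$, $\phi=1$, and $\cH[i\rho]=0$ by Lemma
\ref{K:lem}. So
\begin{equation}\label{m1:eq}
m_1=Q[\rho].
\end{equation}
All coefficients in \eqref{pair:eq} and \eqref{half:eq} are real. We may therefore
treat the real and imaginary parts of a pair separately, and from now on the
pairs are real.

\subsection{Reduction to a linear pencil}
Let $1\le k\le n/2$, so that $s>0$. The pairs satisfying \eqref{pair:eq} are
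exactly those of the form
\begin{equation}\label{param:eq}
w_{\rm o}=\phi\rho+sz,\qquad w_{\rm e}=h\chi+cNz+y,\qquad z\in Z,\ y\in Y,
\end{equation}
and the representation is unique. Instead of $\phi$ we use the variable
\[
\sigma=ch+s\phi-\kappa^{-1}\ell_0(z).
\]
Thus $(h,\sigma,y,z)\in\R\times\R\times Y\times Z$ are independent linear
coordinates on the space of pairs. Put $D=Q[\chi]-m_0$; this number does not
depend on $k$. By Lemma \ref{bvp:lem},
$Q[\chi,Nz]=Q[\chi,z]=-\ell_0(z)-\ell_1(z)$. Using also \eqref{m1:eq}, we find
\begin{align*}
Q[w_{\rm e}]-m_0h^2&=Dh^2-2ch\bigl(\ell_0(z)+\ell_1(z)\bigr)+c^2Q[Nz]+Q[y],\\
Q[w_{\rm o}]-m_1\phi^2&=-2s\phi\,\ell_0(z)+s^2Q[z].
\end{align*}
Substitution into \eqref{half:eq} gives
\begin{equation}\label{red:eq}
\frac{\cH[w]}{2n}=Q[y]+\kappa\sigma^2+Dh^2-2ch\,\ell_1(z)
+s^2Q[z]+c^2Q[Nz]-\kappa^{-1}\ell_0(z)^2 .
\end{equation}

\begin{lemma}\label{D:lem}
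$D=\cos\beta\;\ell_1(z_*)>0$.
\end{lemma}

\begin{proof}
Consider $w_*=-(\p_1u+i\p_2u)\in W_1\cap K$. For this function
$w_{\rm e}=-\p_1u$ and $w_{\rm o}=-\p_2u$, so $h=1$, $\phi=0$ and $z=z_*$. By
Lemma \ref{K:lem} it is a stationary point of the form \eqref{red:eq} with $k=1$.
Differentiation in $h$ at fixed $\sigma,y,z$ gives the equality. The positivity
follows from Lemma \ref{ell:lem}.
\end{proof}

Now we can define the Dirichlet--Neumann forms on $Z$:
\[
t_0[z]=Q[z]-\kappa^{-1}\ell_0(z)^2,\qquad
t_1[z]=Q[z-Nz]+D^{-1}\ell_1(z)^2 .
\]
Since $Q[z]=Q[Nz]+Q[z-Nz]$, the pencil $t(\mu)=t_0-\mu t_1$ can be written as
\begin{equation}\label{pencil:eq}
t(\mu)[z]=(1-\mu)Q[z]+\mu Q[Nz]-\kappa^{-1}\ell_0(z)^2-\mu D^{-1}\ell_1(z)^2 .
\end{equation}
By $\ker t(\mu)$ we mean the set of $z\in Z$ such that $t(\mu)[z,z']=0$ for all
$z'\in Z$.

\begin{theorem}\label{pencil:thm}
For $1\le k\le n/2$, in the coordinates introduced above,
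\begin{equation}\label{squares:eq}
\frac{\cH[w]}{2n}=Q[y]+\kappa\sigma^2+D\bigl(h-cD^{-1}\ell_1(z)\bigr)^2
+t(\cos^2k\beta)[z].
\end{equation}
Moreover, $z_*\in\ker t(\cos^2\beta)$.
\end{theorem}

\begin{proof}
Completing the square in \eqref{red:eq} we get \eqref{squares:eq}. The quantities
$y$, $\sigma$, $h-cD^{-1}\ell_1(z)$ and $z$ are again independent coordinates. So
the stationarity of $w_*$ with respect to $z$ gives the second claim.
\end{proof}

\section{Proof of the main result}

By Theorem \ref{pencil:thm}, all non-zero quasi-momenta are described by a single
linear pencil, for which we know one positive null vector. A Perron--Frobenius
argument of the standard kind turns this information into positivity.

\subsection{An abstract lemma}

\begin{lemma}\label{abs:lem}
Let $\mathfrak Z$ be a closed subspace of the real space $H^1(G)$ such that
$|z|\in\mathfrak Z$ whenever $z\in\mathfrak Z$. Let $\mathfrak t_0$,
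$\mathfrak t_1$ be bounded symmetric forms on $\mathfrak Z$, let
$\mathfrak t(\mu)=\mathfrak t_0-\mu\mathfrak t_1$, and let $\mu_*>0$. Assume that
\begin{enumerate}
\item the form $\mathfrak t(\mu_*)[z]+C\|z\|_{L_2}^2$ is coercive on
$\mathfrak Z$ for some $C$;
\item $\mathfrak t(\mu)[|z|]\le\mathfrak t(\mu)[z]$ for all $z\in\mathfrak Z$ and
$0\le\mu\le\mu_*$;
\item $\mathfrak t_1[z]>0$ for all non-zero $z\ge0$;
\item $\ker\mathfrak t(\mu_*)$ contains a non-zero function $z_*\ge0$, and every
non-zero non-negative element of this kernel is positive a.e.
\end{enumerate}
Then $\mathfrak t(\mu_*)[z]\ge0$, with equality only for multiples of $z_*$, and
$\mathfrak t(\mu)[z]>0$ for all $z\ne0$ and $0\le\mu<\mu_*$.
\end{lemma}

\begin{proof}
By (1) and the compactness of the embedding $H^1(G)\subset L_2(G)$, the form
$\mathfrak t(\mu_*)$ attains its minimum $E$ on the set $\|z\|_{L_2}=1$. By (2)
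there is a minimizer $z_0\ge0$. Its Euler equation gives
\[
E\,(z_0,z_*)_{L_2}=\mathfrak t(\mu_*)[z_0,z_*]=0,
\]
so $E=0$ by (4). Thus $\mathfrak t(\mu_*)\ge0$, and the set where this form
vanishes is its kernel. By (2) the kernel contains, along with $z$, the functions
$|z|\pm z$. By (4) one of them is zero. So each non-zero element of the kernel
has a strict sign a.e., and none of them is orthogonal to $z_*$ in $L_2$. Hence
the kernel is one-dimensional. Finally, for $z\ne0$ and $0\le\mu<\mu_*$,
\[
\mathfrak t(\mu)[z]\ge\mathfrak t(\mu)[|z|]
=\mathfrak t(\mu_*)[|z|]+(\mu_*-\mu)\,\mathfrak t_1[|z|]>0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

\begin{lemma}\label{check:lem}
The forms $t_0$, $t_1$ on $Z$ satisfy the conditions of Lemma \ref{abs:lem} with
$\mu_*=\cos^2\beta$.
\end{lemma}

\begin{proof}
(1) By \eqref{pencil:eq} and Lemma \ref{u:lem}(2), the form $t(\mu_*)$ differs from
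the coercive form $\sin^2\beta\,\|\n z\|^2+\cos^2\beta\,\|\n Nz\|^2$ by a compact
one. For any $\epsilon>0$ a compact form is bounded in absolute value by
$\epsilon\|z\|_{H^1}^2+C_\epsilon\|z\|_{L_2}^2$.

(2) We have $Q[|z|]=Q[z]$. The function $|Nz|$ vanishes on $S$ and equals $|z|$
on $R$, so it lies in $|z|+Y$. By Lemma \ref{bvp:lem}(1),
\[
Q[N|z|]\le Q[|Nz|]=Q[Nz].
\]
The claim now follows from \eqref{pencil:eq} and Lemmas \ref{ell:lem},
\ref{D:lem}.

(3) Both terms of $t_1$ are non-negative. If $t_1[z]=0$, then $z=Nz$ by Lemma
\ref{max:lem}. So $z$ is a solution vanishing on $A$, and $Q[z,\,\cdot\,]=0$ on
$Y$. For $z\ge0$, Lemma \ref{hopf:lem} with $\Gamma=A$ gives $z=0$.

(4) The function $z_*$ is supplied by \eqref{zstar:eq} and Theorem
\ref{pencil:thm}. If $\varphi\in H_0^1(G)$, then $N\varphi=0$ and
$\ell_0(\varphi)=\ell_1(\varphi)=0$, so
$t(\mu_*)[z,\varphi]=\sin^2\beta\;Q[z,\varphi]$. Thus all elements of the kernel
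are solutions in $G$, and Lemma \ref{max:lem} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The conditions \eqref{constr:eq} hold automatically on $W_k$ for $k\ne0$. So each
Floquet component of $w$ satisfies them, and it suffices to consider $w\in W_k$
with $0\le k\le n/2$.

Let $2\le k\le n/2$. Then $\cos^2k\beta<\cos^2\beta$. By Lemmas \ref{max:lem},
\ref{D:lem}, \ref{abs:lem} and \ref{check:lem}, the four terms in
\eqref{squares:eq} are non-negative, and they vanish simultaneously only if
$y$, $\sigma$, $z$ and $h$ are all zero. Hence $\cH[w]>0$ for $w\ne0$.

Let $k=1$. The same lemmas show that the form \eqref{squares:eq} is
non-negative, and that it vanishes only if $z$ is a multiple of $z_*$, $y=0$,
$\sigma=0$ and $h=cD^{-1}\ell_1(z)$. So its null space is one-dimensional, and it
is spanned by $w_*\in K$.

Let $k=0$. The first condition in \eqref{constr:eq} means that $h=0$, so
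$v=w-i\phi\rho\in H_0^1(P)$. Since $\rho$ is odd in $x_2$, the second condition
gives $\int_Pfv\,dx=0$. By Lemma \ref{K:lem}, $\cH[w]=\cH[v]=Q_P[v]$. By Lemma
\ref{u:lem}(3) this is positive unless $v=0$, in which case $w\in K$.
\end{proof}

In view of the derivation given in Section 2, Theorem \ref{t1} is now proved.

\end{document}
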